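\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage{parskip}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}

\title{On prime values of many forms in few variables}
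\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H_1,\ldots,H_k$ be pairwise non-proportional Hermitian forms of rank at least three over a quadratic field. We show that the polynomials $H_i+b_i$ are simultaneously prime infinitely often, unless there is a local obstruction. This proves Schinzel's hypothesis for a class of systems containing arbitrarily many absolutely irreducible, possibly definite, quadratic forms in six variables. We deduce a local-global principle for simultaneous prime values of any number of pairwise non-proportional linear forms on the zero set of $R$ forms of degree at most $d$, provided their Birch rank is large in terms of $R$ and $d$ alone.
\end{abstract}

\maketitle

\section{Introduction.} Schinzel's hypothesis, and its extension to points on varieties by Bourgain, Gamburd and Sarnak \cite{BGS}, predict that irreducible polynomials take prime values simultaneously whenever local conditions allow it. For linear forms, no two of which are proportional, this is the theorem of Green, Tao and Ziegler \cite{GT,GTZ}. It permits any number of forms in as few as two variables.

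For non-linear problems the main tool has been the circle method of Birch \cite{Birch}. Cook and Magyar \cite{CM} used it to count the prime solutions of systems of large rank, and Yamagishi \cite{Yam} treated systems of differing degrees. See \cite{LZ,DY} for better bounds on the rank, and \cite{DS} for prime values of a single polynomial. In these results the rank has to grow with the number of equations, linear ones included. Every combination of the linear equations must also involve many variables. Magyar \cite{Mag} recently dispensed with rank conditions for forms of odd degree, at the price of setting some variables to zero and letting the others be bounded multiples of primes. Earlier, Br\"udern, Dietmann, Liu and Wooley \cite{BDLW} had found solutions of this kind on linear subspaces of the variety.

Little is known when the number of variables is fixed and the number of non-linear polynomials is arbitrary. In the cases that we are aware of, the polynomials are linear in a common variable, as in the work of Tao and Ziegler \cite{TZ}, or they are norms of linear forms over a number field, as in the work of Kai \cite{Kai}. One quadratic form together with linear forms is the subject of \cite{FI,GS,AW}.

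In this paper we prove Schinzel's hypothesis for any number of Hermitian forms of rank at least three. These may be positive definite, in which case they are not linear in any direction. We then use Hermitian forms in place of linear subspaces. For homogeneous systems this reduces the hypothesis on the linear equations, in the local-global principle of Cook, Magyar and Yamagishi, to the one needed by Green, Tao and Ziegler.

\section{Main results.} Let $K=\Q(\sqrt\Delta)$ be a real or imaginary quadratic field, with $\Delta$ a square-free integer. A Hermitian form on $K^r$ is a function $H(v)=\sum a_{jl}v_j\bar v_l$ with $a_{lj}=\bar a_{jl}\in K$, and its rank is that of the matrix $(a_{jl})$. It is a rational quadratic form in $2r$ variables. A lattice in $K^r$ is the $\Z$-span of a $\Q$-basis.

\begin{thm}\label{thm:H}
Let $H_1,\ldots,H_k$ be pairwise non-proportional Hermitian forms of rank at least $3$ on $K^r$, taking integer values on a lattice $\LL$, and let $b_1,\ldots,b_k\in\Z$. Assume that no prime divides $\prod_i(H_i(v)+b_i)$ for all $v\in\LL$. Let $\Omega\subseteq K^r\otimes\R$ be a non-empty bounded open set on which every $H_i$ is positive, and put
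\[
\NN(X)=\#\{v\in\LL\cap X\Omega:\ H_1(v)+b_1,\ldots,H_k(v)+b_k\ \text{are all prime}\}.
\]
Then $\NN(X)\to\infty$ as $X\to\infty$. If the forms are non-degenerate, then there is a constant $C$ such that
\begin{equation}\label{eq:count}
\NN(X)\geq X^{2r}\exp\big(-C(\log\log X)^2\big)
\end{equation}
for all sufficiently large $X$.
\end{thm}

Since $\Omega$ may be shrunk at will, the points $v$ obtained are Zariski dense. As an example, let $Q_1,\ldots,Q_k$ be any pairwise non-proportional positive definite integral ternary quadratic forms. Then $Q_i(x)+Q_i(y)$ is Hermitian in $x+y\sqrt{-1}$, so the $k$ numbers $Q_i(x)+Q_i(y)+1$ are all prime for $X^{6-o(1)}$ points $(x,y)\in[-X,X]^6$.

Our second result concerns forms of any degree. Let $\FF=(f_1,\ldots,f_R)$ be a system of integral forms in $s$ variables, of degrees between $2$ and $d$. For each degree, consider the complex locus where the gradients of the forms of that degree are linearly dependent. The least codimension of these loci is the Birch rank $B(\FF)$. A zero of $\FF$ is non-singular if the Jacobian matrix of the whole system has rank $R$ there.

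\begin{thm}\label{thm:F}
There is a number $B_0=B_0(R,d)$ with the following property. Let $B(\FF)\geq B_0$, and let $\ell_1,\ldots,\ell_k$ be any number of pairwise non-proportional integral linear forms. Assume that $\FF$ has a non-singular real zero $x_\infty$ at which every $\ell_i$ is positive and, for each prime $p$, a non-singular zero $x_p\in\Z_p^s$ at which every $\ell_i$ is a unit. Then every open cone containing $x_\infty$ contains infinitely many $x\in\Z^s$ such that $\FF(x)=0$ and $\ell_1(x),\ldots,\ell_k(x)$ are all prime.
\end{thm}

To compare this with \cite{CM,Yam}, take $R$ non-linear homogeneous equations in $k$ prime unknowns, together with linear equations defining a subspace $V\subseteq\Q^k$. Apply Theorem \ref{thm:F} on $V\cap\Z^k$, with the coordinates as the forms $\ell_i$. We get the local-global principle as soon as no two coordinates are proportional on $V$ and the non-linear forms have rank at least $B_0(R,d)$ on $V$. The number of linear equations plays no role, and they may be as short as $p_1+p_3=2p_2$. Note also that the theorem covers hypersurfaces such as $x_1^4+\dots+x_{s-1}^4=x_s^4$, which contain no real projective lines.

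We do not obtain asymptotic formulae. Binary Hermitian forms, and systems of quadratic forms with no common Hermitian structure, remain outside the method.

The proof of Theorem \ref{thm:H} has three stages. First we scale some of the variables by multipliers $\mu\in K$ that all have the same norm. Along a fixed direction, changing $\mu$ merely translates each $H_i$. Next, an inequality valid for arbitrary families of translations removes all but one of the forms. Using it twice, we reach an average that is bounded by a Gowers norm. Finally, we replace the primes by a sieve model. For Theorem \ref{thm:F} we map $\Z[\sqrt{-1}]^3$ into the variety by Hermitian forms.

\section{The main tools of the proof.}

Let $\OO$ be the ring of integers of $K$, and write $\Nm z=z\bar z$ and $\Tr z=z+\bar z$. We identify $\OO$ with $\Z^2$ and write $|z|$ for the maximum norm, so that $|zz'|\ll|z||z'|$. The symbol $\E$ denotes an average, $X$ is a large parameter, and
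\[
\langle F(z)\rangle=X^{-2}\sum_{z\in\OO}F(z).
\]

The first tool is the following inequality. It makes no assumption on the structure of the shifts.

\begin{prop}[Elimination Lemma]\label{prop:elim}
Let $m\geq1$ and $J=2^m$. There is a set of words $\WW_m\subseteq\{0,\ldots,m\}^J$, with $|\WW_m|=2^{J-1}$, for which the following holds. Let $\Theta$ be a finite non-empty set, let $c_0,\ldots,c_m:\Theta\to\OO$ satisfy $|c_j|\leq CX$, and let $F_0,\ldots,F_m:\OO\to[-1,1]$ be supported in $|z|\leq CX$. For a word $w$ and $\bth\in\Theta^J$ put
\[
c_w(\bth)=c_{w_1}(\theta_1)+\dots+c_{w_J}(\theta_J).
\]
Then
\[
\Big(\E_{\theta\in\Theta}\Big|\Big\langle\prod_{j=0}^mF_j(z+c_j(\theta))\Big\rangle\Big|\Big)^{|\WW_m|}
\ll_{m,C}\ \E_{\bth\in\Theta^J}\Big|\Big\langle\prod_{w\in\WW_m}F_0(z+c_w(\bth))\Big\rangle\Big| .
\]
\end{prop}

The proof is in the Appendix. It was suggested by the way Chung \cite{Chung} and Conlon \cite{Conlon} find short cycles in dense subgraphs of the hypercube. It uses only the standard box inequality: if $\Phi$ is a real function on $\Theta^J$, and each $B_l$ is bounded by $1$ and independent of $\theta_l$, then $J$ applications of the Cauchy--Schwarz inequality give
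\begin{equation}\label{eq:box}
\Big|\E_{\bth}\,\Phi(\bth)\prod_{l=1}^JB_l(\bth)\Big|^{2^J}\leq\E_{(\theta_{l,0},\theta_{l,1})_{l\leq J}}\prod_{\omega\in\{0,1\}^J}\Phi(\theta_{1,\omega_1},\ldots,\theta_{J,\omega_J}).
\end{equation}

We shall need to know that the new shifts are usually distinct. Suppose that $\Theta\subseteq K$ and that $\beta_0,\ldots,\beta_m\in K$ are distinct. Then, for all but a proportion $O_m(|\Theta|^{-1})$ of the $\bth\in\Theta^J$,
\begin{equation}\label{eq:sep}
\text{the numbers }\ \theta_1\beta_{w_1}+\dots+\theta_J\beta_{w_J}\quad(w\in\WW_m)\ \text{ are distinct.}
\end{equation}
Indeed, if $w_l\neq w_l'$, then a coincidence between $w$ and $w'$ determines $\theta_l$ in terms of the other entries.

The second tool is the Gowers uniformity of the primes. For a real function $f$ on $\Z$ supported in $|n|\ll X^2$, set
\[
\|f\|_{U^m}^{2^m}=X^{-2m-2}\sum_{n\in\Z}\ \sum_{\mathbf h\in\Z^m}\ \prod_{\omega\in\{0,1\}^m}f(n+\omega\cdot\mathbf h).
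\]
Let $N\asymp X^2$ and $Q=\exp((\log N)^{1/10})$. The Siegel model of Tao and Ter\"av\"ainen \cite{TT} for the von Mangoldt function $\Lambda$ is
\[
\Lambda^\sharp(n)=\big(1-n^{\beta-1}\chi(n)\big)\prod_{p<Q}\frac{p}{p-1}\mathbf 1_{p\nmid n}.
\]
Here $\chi$ is the primitive quadratic character of conductor at most $Q$ whose $L$-function has a real zero $\beta>1-c_0/\log Q$, where $c_0$ is a small absolute constant. If there is no such character, the first factor is omitted. Note that $0\leq\Lambda^\sharp(n)\ll\log X$ for $n\geq 1$. The following bound rests on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}.

\begin{thm}[Leng {\cite[Section 5]{Leng}}]\label{thm:leng}
For every $m\geq2$ there is $c_m>0$ such that
\[
\|(\Lambda-\Lambda^\sharp)\mathbf 1_{[1,N]}\|_{U^m}\ll\exp(-(\log N)^{c_m}).
\]
\end{thm}

As in \cite{GS}, this is strong enough to let us treat $\Lambda/\log X$ as a bounded function. The remaining tools are needed only for Theorem \ref{thm:F}.

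\begin{thm}[Browning--Heath-Brown {\cite[Theorem 1.2 and Section 1]{BHB}}]\label{thm:bhb}
Let $\GG$ be a system of integral forms in $n$ variables, whose degrees have sum $\mathcal D$ and whose Birch rank is sufficiently large in terms of $\mathcal D$. Fix a box $\BB$ and a residue class modulo $q$. The number of integer zeros of $\GG$ in $P\BB$ which lie in this class is
\[
\Big(\sigma_\infty\prod_p\sigma_p+o(1)\Big)P^{n-\mathcal D}\qquad(P\to\infty).
\]
The density $\sigma_\infty$ depends only on $\GG$ and $\BB$, and $\sigma_p$ only on $\GG$ and the $p$-part of the congruence condition. The product is positive if there is a non-singular real zero in the interior of $\BB$ and, for each $p$, a non-singular zero in $\Z_p^n$ in the given class.
\end{thm}

\begin{thm}[Brauer \cite{Brauer}, Wooley \cite{Wooley}; Dol'nikov--Karasev \cite{DK}]\label{thm:sub}
Consider $R$ forms of degrees between $1$ and $d$ in $n$ variables, where $n$ is sufficiently large in terms of $R$ and $d$.
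\begin{enumerate}
\item Over any $\Q_p$, the forms vanish on a common subspace of dimension $8$.
\item Over $\R$, there is a subspace of dimension $8$ on which the forms of odd degree vanish and each form of even degree $e$ is a constant multiple of $\|u\|^e$, where $\|u\|$ is the Euclidean norm.
\end{enumerate}
\end{thm}

Part (2) is proved in \cite{DK} for one form, and follows for several by passing to nested subspaces.

\section{Elimination and control by a Gowers norm.}

In this section $r\geq3$ and the forms $H_i$ are non-degenerate and pairwise non-proportional. We write $H_i(v,v')$ for the associated sesquilinear forms, which are linear in $v$. Implied constants may depend on the forms and on $\LL$. We begin by completing the square in all the forms at once.

\begin{lem}\label{lem:coord}
There are $K$-linear coordinates $v=(z,t,y)\in K\times K\times K^{r-2}$ in which $\LL\subseteq\OO^r$ and
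\begin{equation}\label{eq:coord}
H_i(z,t,y)=a_i\Nm(z+\psi_i(t,y))+h_i(t,y),\qquad h_i(t,y)=a_i'\Nm t+g_i(y-tu_i).
\end{equation}
Here $a_i,a_i'\in\Q^\times$ and $u_i\in\OO^{r-2}$, the $\psi_i$ are linear forms with coefficients in $\OO$, and the $g_i$ are non-degenerate Hermitian forms. Moreover, if $\psi_0=0$, then for each $1\leq j\leq k$ the numbers $\psi_0(1,u_j),\ldots,\psi_k(1,u_j)$ are distinct.
\end{lem}

\begin{proof}
Choose $e_1$ so that $a_i=H_i(e_1)\neq0$ for all $i$ and the linear forms $\Psi_i=H_i(\cdot,e_1)/a_i$ are distinct. A generic vector will do. Indeed, if $H_l(e)H_i(\cdot,e)=H_i(e)H_l(\cdot,e)$ for all $e$, then $H_i/H_l$ has zero differential and is constant.

Next choose a hyperplane $W$ containing $e_1$, and let $n_j$ span its orthogonal complement with respect to $H_j$. As $W$ varies, $n_j$ runs over all directions in $\ker\Psi_j$. The form $H_j$ does not vanish identically on $\ker\Psi_j$. Nor does $\Psi_i-\Psi_l$ for $i\neq l$, since it is non-zero and vanishes at $e_1$. So for generic $W$ and every $j$, we have $H_j(n_j)\neq0$ and the numbers $\Psi_1(n_j),\ldots,\Psi_k(n_j)$ are distinct.

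Take a basis $e_1,\ldots,e_r$ in which $W$ is given by $t=0$. Write $\Psi_i=z+\psi_i(t,y)$, and normalize $n_j=(\ast,1,u_j)$. Splitting off the $H_i$-orthogonal vectors $e_1$ and $n_i$ gives \eqref{eq:coord}, and $\psi_1(1,u_j),\ldots,\psi_k(1,u_j)$ are distinct. Adding a generic multiple of $e_1$ to $e_2$ makes them non-zero as well. Finally, multiply the coordinates $t$, $y$ and $z$, in this order, by sufficiently divisible positive integers. This achieves the integrality conditions.
\end{proof}

Fix a positive integer $D$ such that $Da_i,Da_i'\in\Z$ and $Dg_i$ is integer-valued on $\OO^{r-2}$, for all $i$.

\begin{thm}\label{thm:gvn}
There are $m\geq2$ and $c>0$, depending only on $k$, such that the following holds. Let $1\leq M\leq X^{1/2}$, and let $\UU\subseteq\OO$ be a non-empty set whose elements satisfy $\Nm\mu=M$ and $|\mu|\ll M^{1/2}$. Let $\mathcal Z,\mathcal T\subseteq\OO$ and $\mathcal Y\subseteq\OO^{r-2}$ be sets on which
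\begin{equation}\label{eq:ranges}
|z|\ll X,\qquad|t|\ll X/M,\qquad|y|\ll X/M^{1/2},
\end{equation}
respectively. Let $\phi_1,\ldots,\phi_k:\Z\to[-1,1]$ be supported in $|n|\ll X^2$, and suppose that $\|\phi_j\|_{U^m}\leq\rho^2$ for some $j$, where $X^{-1}\leq\rho\leq1$. Then
\[
\delta:=\frac{M^r}{X^{2r}}\Big|\E_{\mu,\nu\in\UU}\sum_{z\in\mathcal Z,\,t\in\mathcal T,\,y\in\mathcal Y}\ \prod_{i=1}^k\phi_i\big(DH_i(z,\mu\nu t,\mu y)\big)\Big|\ll\big(|\UU|^{-1}+\rho M^3\log X\big)^c.
\]
\end{thm}

Put $\phi=\phi_j$ and $a=Da_j$. For $n\in\Z$ define
\[
F_n(z)=\phi(a\Nm z+n)\,\mathbf 1_{|z|\leq C_0X},
\]
where $C_0$ is a large constant. Call $\zeta\in\OO$ \emph{exceptional} if it is an integer multiple of some $\zeta'\in\OO$ with $|\zeta'|\leq\rho X$. The number of exceptional $\zeta$ with $|\zeta|\ll X$ is
\begin{equation}\label{eq:exc}
\ll1+\sum_{0<|\zeta'|\leq\rho X}X/|\zeta'|\ll\rho X^2 .
\end{equation}
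The next lemma treats the average to which Theorem \ref{thm:gvn} will be reduced.

\begin{lem}\label{lem:linear}
Let $m\geq2$, and let $\zeta_1,\ldots,\zeta_m\in\OO$ have size $O(X)$. If none of the differences $\zeta_l-\zeta_1$ with $2\leq l\leq m$ is exceptional, then
\[
X^{-2}\sum_{n\in\Z}\Big\langle\prod_{l=1}^mF_n(z+\zeta_l)\Big\rangle\ll\rho+\rho^{-1}\|\phi\|_{U^m}.
\]
\end{lem}

\begin{proof}
Let $\lambda_l(z)=a\Tr\big(z(\bar\zeta_l-\bar\zeta_1)\big)$. After replacing $n$ by $n-a\Nm(z+\zeta_1)$, the left side becomes
\[
X^{-4}\sum_{z\in\BB}\sum_n\phi(n)\prod_{l=2}^m\phi^{(l)}(n+\lambda_l(z)),
\]
where the $\phi^{(l)}$ are translates of $\phi$ and $\BB$ is a box with sides $O(X)$. Replace $z$ by $z+z_2+\dots+z_m$ and $n$ by $n-\lambda_2(z_2)-\dots-\lambda_m(z_m)$, and average over $|z_l|\leq\rho X$. Keeping $z$ in the original box causes an error $O(\rho)$. Let $S$ be the resulting expression.

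The argument of $\phi^{(l)}$ is now independent of $z_l$, and only $O(X^2)$ values of $n$ contribute. Hence \eqref{eq:box} and H\"older's inequality give
\[
|S|^{2^{m-1}}\ll X^{-2}\,\E\sum_n\prod_{\omega\in\{0,1\}^{m-1}}\phi(n+\omega\cdot\mathbf h),\qquad\mathbf h=\big(\lambda_l(z_{l,0}-z_{l,1})\big)_{2\leq l\leq m},
\]
where the average is over $|z_{l,0}|,|z_{l,1}|\leq\rho X$.

If $\lambda_l(z)=0$ with $0\neq z\in\OO$, then $z\sqrt\Delta$ is a rational multiple of $\zeta_l-\zeta_1$. As this difference is not exceptional, $|z|\gg\rho X$. Thus each entry of $\mathbf h$ takes any given value with probability $O((\rho X)^{-2})$. The entries are independent and of size $O(X^2)$, so
\[
|S|^{2^{m-1}}\ll\rho^{-2(m-1)}X^{-2m}\sum_{|\mathbf h|\ll X^2}\Big|\sum_n\prod_\omega\phi(n+\omega\cdot\mathbf h)\Big|\ll\rho^{-2(m-1)}\|\phi\|_{U^m}^{2^{m-1}},
\]
by the Cauchy--Schwarz inequality in $\mathbf h$. Since $2(m-1)\leq2^{m-1}$, the lemma follows.
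\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gvn}]
Below, averages over $t$ and $y$ are taken over full boxes of the shape \eqref{eq:ranges}. The exponents $C_1$ and $C_2$ depend only on $k$.

\emph{Step 1: removing the other forms.} Since $\Nm\mu=M$, we have
\[
H_i(z,\mu\nu t,\mu y)=a_i\Nm\big(z+\mu\psi_i(\nu t,y)\big)+Mh_i(\nu t,y).
\]
Fix $\nu$, $t$ and $y$. Then the $i$-th factor in $\delta$ is a function of $z+\mu\psi_i(\nu t,y)$, and this function does not depend on $\mu$. It may be cut off at $C_0X$ without changing the sum. The factor $\mathbf 1_{\mathcal Z}(z)$ has the same form, with $\psi_0=0$.

Apply Proposition \ref{prop:elim} to these $k+1$ functions, with $\theta=\mu$ and with the $j$-th function as the one to be kept. By H\"older's inequality in $\nu$, $t$ and $y$,
\[
\delta^{C_1}\ll\E_{\bmu}\,\E_{\nu,t,y}\Big|\Big\langle\prod_wF_n\big(z+L_w(\nu t,y)\big)\Big\rangle\Big|,\qquad n=DMh_j(\nu t,y),\quad L_w=\sum_l\mu_l\psi_{w_l}.
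\]

\emph{Step 2: making the shifts independent of $y$.} Replace $y$ by $y+\nu tu_j$. The terms are non-negative and $|\nu tu_j|\ll X/M^{1/2}$. So, at the cost of a constant factor, we may let the new $y$ run over a box independent of $\nu$ and $t$. By \eqref{eq:coord} we now have
\begin{equation}\label{eq:n}
n=n(t,y)=DM^2a_j'\Nm t+DMg_j(y),
\end{equation}
which does not involve $\nu$. The shifts become
\[
\nu t\beta_w+L_w(0,y),\qquad\beta_w=\sum_l\mu_l\psi_{w_l}(1,u_j),
\]
and both terms have size $O(X)$.

Fix $\bmu$, $t$ and $y$. Apply Proposition \ref{prop:elim} again, this time with $\theta=\nu$, to the functions $F_n(\,\cdot+L_w(0,y))$ and the shifts $\nu t\beta_w$. Only one of these functions is kept, so its offset $L_w(0,y)$ disappears on translating $z$. Thus
\[
\delta^{C_2}\ll\E_{\bmu,\bnu}\,\E_{t,y}\Big|\Big\langle\prod_{l=1}^{m_0}F_{n(t,y)}(z+\gamma_lt)\Big\rangle\Big| ,
\]
where $m_0$ depends only on $k$, and the $\gamma_l\in\OO$ depend only on $(\bmu,\bnu)$ and have size $O(M)$.

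By Lemma \ref{lem:coord} and \eqref{eq:sep}, the $\beta_w$ are distinct for all but a proportion $O(|\UU|^{-1})$ of the $\bmu$. When they are, \eqref{eq:sep} shows that the $\gamma_l$ are distinct for all but a proportion $O(|\UU|^{-1})$ of the $\bnu$. Consequently there are distinct $\gamma_1,\ldots,\gamma_{m_0}\in\OO$ of size $O(M)$ such that
\begin{equation}\label{eq:step2}
\delta^{C_2}\ll|\UU|^{-1}+\E_{t,y}|S(n(t,y),t)|,\qquad S(n,t)=\Big\langle\prod_{l=1}^{m_0}F_n(z+\gamma_lt)\Big\rangle .
\end{equation}

\emph{Step 3: making $n$ a free variable.} Let $Y=X/M^{1/2}$. The equation $g_j(y)=g_j(y')$ is a non-degenerate bilinear equation in the vectors $y-y'$ and $y+y'$, each of which has $2r-4\geq2$ integer coordinates. Recall that $x_1x_2+x_3x_4=b$ has $O(Y^2\log Y)$ integer solutions of size $O(Y)$, uniformly in $b$. It follows that $g_j(y)=g_j(y')$ for a proportion $O(Y^{-2}\log Y)$ of the pairs $(y,y')$. By \eqref{eq:n} and the Cauchy--Schwarz inequality,
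\[
\big(\E_{t,y}|S(n(t,y),t)|\big)^2\ll M(\log X)\ \E_t\,X^{-2}\sum_{n\in\Z}S(n,t)^2 .
\]
Put $m=2m_0$. Expanding the square, we have
\[
S(n,t)^2=X^{-2}\sum_{\zeta\in\OO,\ |\zeta|\ll X}\Big\langle\prod_{l=1}^mF_n(z+\zeta_l)\Big\rangle,\qquad\zeta_l=\gamma_lt,\quad\zeta_{m_0+l}=\gamma_lt+\zeta\quad(l\leq m_0).
\]
The maps $t\mapsto(\gamma_l-\gamma_1)t$ with $l\geq2$ are injective, and $t$ takes $\gg X^2/M^2$ values. So by \eqref{eq:exc}, some $\zeta_l-\zeta_1$ with $l\geq2$ is exceptional for only a proportion $O(\rho M^2)$ of the pairs $(t,\zeta)$. We bound these pairs trivially and apply Lemma \ref{lem:linear} to the others. This gives
\[
\E_t\,X^{-2}\sum_nS(n,t)^2\ll\rho M^2,
\]
and the theorem follows from \eqref{eq:step2}.
\end{proof}

\section{Scaling the variables: Finding prime values.}

We now prove Theorem \ref{thm:H}, starting with the case of non-degenerate forms. We keep the coordinates of Lemma \ref{lem:coord}.

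Let $q_0$ be a positive multiple of $8D\prod_iDa_i$ and of all primes up to $4k$, such that $q_0\OO^r\subseteq\LL$. Put $q=q_0^2$. By the local hypothesis and the Chinese remainder theorem, there is $v_0\in\LL$ for which all $H_i(v_0)+b_i$ are coprime to $q$. Every $v\in v_0+q\OO^r$ lies in $\LL$ and satisfies $H_i(v)\equiv H_i(v_0)\pmod{q_0}$.

Take $N\asymp X^2$ larger than all values of the $H_i+b_i$ on $X\Omega$. If the character $\chi$ in $\Lambda^\sharp$ is present, let $q^*$ be its conductor and $p^*$ the largest prime factor of $q^*$. As $X\to\infty$ we have $\beta\to1$, which forces $q^*\to\infty$. The odd part of $q^*$ is square-free and $16\nmid q^*$, so $p^*\to\infty$ as well. In particular, we may assume that $p^*\nmid q$.

\begin{lem}\label{lem:mult}
Fix $\eta>0$. For every integer $\kappa\geq1$ there are a positive integer $M\leq\exp(O(\kappa^2))$, not divisible by $p^*$, and a set $\UU\subseteq1+q\OO$ of $2^\kappa$ elements, such that
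\[
\Nm\mu=M\quad\text{and}\quad|\mu M^{-1/2}-1|\leq\eta\qquad(\mu\in\UU).
\]
\end{lem}

\begin{proof}
Let $T$ be large in terms of $q$, $\Delta$ and $\eta$. For $1\leq j\leq\kappa$ put $\alpha_j=m_j+q\sqrt\Delta$, where $m_j\equiv1\pmod q$ and $4^jT\leq m_j\leq4^jT+3q$. There are at least three choices of $m_j$, so we can arrange that $p^*\nmid\Nm\alpha_j$. Let $M=\prod_j\Nm\alpha_j$, and let $\UU$ consist of the products containing exactly one of $\alpha_j,\bar\alpha_j$ for each $j$.

In $K\otimes\R$ we have $\alpha_j=(\Nm\alpha_j)^{1/2}\exp(\varphi_j\sqrt\Delta)$, with a real number $\varphi_j=(1+O(T^{-1}))q/(4^jT)$. The elements of $\UU$ are therefore $M^{1/2}\exp(\sqrt\Delta\sum_j\pm\varphi_j)$. The sums $\sum\pm\varphi_j$ are $O(T^{-1})$, and they are distinct because $0<\varphi_{j+1}<\varphi_j/3$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:H}}
Take $\kappa=\lceil A\log\log X\rceil$, where $A$ is a large constant. Then $M\leq\exp(O((\log\log X)^2))$. Fix a point $(z^*,t^*,y^*)\in\Omega$. Let $\mathcal Z\times\mathcal T\times\mathcal Y$ be the set of $(z,t,y)\in v_0+q\OO^r$ with
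\[
|z/X-z^*|\leq\eta,\qquad|Mt/X-t^*|\leq\eta,\qquad|M^{1/2}y/X-y^*|\leq\eta.
\]
It has $\asymp X^{2r}M^{-r}$ elements. For $\mu,\nu\in\UU$ put
\[
v=(z,\mu\nu t,\mu y),\qquad n_i=H_i(v)+b_i .
\]
If $\eta$ is a small enough constant, then $v\in(v_0+q\OO^r)\cap X\Omega$ and $1\leq n_i\leq N$. Write $\E$ for the average over $\mu,\nu,z,t,y$. We claim that
\begin{equation}\label{eq:model}
\E\prod_{i=1}^k\Lambda^\sharp(n_i)\gg(\log X)^{-2k}.
\end{equation}

Fix $\mu$ and $\nu$. We have $\Lambda^\sharp\geq0$, and $\Lambda^\sharp(n)\geq1$ if $n$ has no prime factor below $Q$ and $\chi(n)=-1$. The last condition is to be ignored if $\chi$ is absent. It suffices to show that all the $n_i$ have these properties for a proportion $\gg(\log X)^{-2k}$ of the triples $(z,t,y)$.

No prime factor of $q$ divides any $n_i$. If $p\nmid q$, then for fixed $t$ and $y$ each $n_i$ is a polynomial of degree two in $z\in\OO/p\OO$, with non-zero leading part $a_i\Nm z$. Hence the proportion $\omega_p$ of triples modulo $p$ with $p\mid n_1\cdots n_k$ satisfies
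\[
\omega_p\leq2k/p\leq1/2.
\]
This holds also when $p\mid M$.

If $\chi$ is present, let $q_1$ be the product of the primes dividing $q^*$ but not $q$; otherwise let $q_1=1$. The values $\chi(n_i)$ depend only on $(z,t,y)$ modulo $q_1$. The map $(z,t,y)\mapsto v$ is a bijection modulo $p^*$. As $p^*$ is large, the $H_i+b_i$ are absolutely irreducible and pairwise non-proportional modulo $p^*$. By Weil's bound, the Legendre symbols $(n_i/p^*)$ therefore take each prescribed pattern of signs on a proportion $2^{-k}+o(1)$ of the classes modulo $p^*$. By the Chinese remainder theorem, $\chi(n_1)=\dots=\chi(n_k)=-1$ on a proportion $\gg\prod_{p\mid q_1}(1-2k/p)$ of the classes modulo $q_1$.

Within each such class the triples form a box with at least $X^{1/2}$ points on each side. They are thus equidistributed modulo every square-free $e\leq X^{1/10}$ coprime to $qq_1$, with relative error $O(eX^{-1/2})$. Since $\log X/\log Q\to\infty$, the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} applies. It shows that a proportion $\gg\prod_{p<Q,\,p\nmid qq_1}(1-\omega_p)$ of them have $n_1\cdots n_k$ free of prime factors below $Q$. This proves \eqref{eq:model}.

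Now replace $\Lambda^\sharp$ by $\Lambda$, one factor at a time. Each error is $O((\log X)^k)$ times a quantity $\delta$ as in Theorem \ref{thm:gvn}. The function $\phi_j$ is given by
\[
\phi_j\big(D(n-b_j)\big)=\frac{\Lambda(n)-\Lambda^\sharp(n)}{C\log X}\qquad(1\leq n\leq N)
\]
for a suitable constant $C$, and is zero elsewhere. The other $\phi_i$ are defined in the same way from $\Lambda$ or $\Lambda^\sharp$. Dilating and translating the support does not alter the Gowers norm. So by Theorem \ref{thm:leng} we may take $\rho=\exp(-(\log X)^{c'})$ for some $c'>0$. The total error is
\[
\ll(\log X)^k\big(2^{-\kappa}+\rho M^3\log X\big)^c=o\big((\log X)^{-2k}\big),
\]
provided $A$ is large enough. Therefore $\E\prod_i\Lambda(n_i)\gg(\log X)^{-2k}$.

There are $O(X)$ proper prime powers up to $N$. By \eqref{eq:coord}, once $\mu,\nu,t,y$ are fixed, $n_i$ takes any given value for $O_\varepsilon(X^\varepsilon)$ choices of $z$. So proper prime powers contribute a negligible amount. For some $\mu$ and $\nu$ we obtain $\gg X^{2r}M^{-r}(\log X)^{-3k}$ distinct points $v$ at which all the $n_i$ are prime. This gives \eqref{eq:count}.

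It remains to treat general forms of rank at least $3$. Consider the triples $(v_1,v_2,v_3)\in\LL^3$ such that all $H_i(v_1)\neq0$ and the $3\times3$ Gram matrices of the $H_i$ are non-singular and pairwise non-proportional. They are the lattice points of a non-empty Zariski open set. Choose $v_1$ in the cone over $\Omega$ so that it belongs to such a triple. If $p>2k$ and $p\nmid\prod_iH_i(v_1)$, then some integer multiple of $v_1$ meets the local condition at $p$. Complete the triple with a vector $v_2$ that meets the local conditions at the finitely many remaining primes. This is possible because residue classes are Zariski dense. The case already proved now applies on the $K$-span of $v_1,v_2,v_3$, and gives $\NN(X)\to\infty$. \qed

\section{Finding Hermitian families of solutions.}

In this section we prove Theorem \ref{thm:F}. Take $K=\Q(\sqrt{-1})$. For $v\in\OO^3$ let $\xi(v)\in\Z^9$ be the vector with entries $|v_a|^2$ for $1\leq a\leq3$, and $\operatorname{Re}v_a\bar v_b$ and $\operatorname{Im}v_a\bar v_b$ for $a<b$. Here $|v_a|$ is the usual absolute value. Let $\tau$ be the linear form with $\tau(\xi(v))=\sum_a|v_a|^2$. We look for an integral $s\times9$ matrix $A$ such that
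\begin{equation}\label{eq:A}
\FF(A\xi(v))=0\qquad\text{for all }v\in\OO^3,
\end{equation}
and such that Theorem \ref{thm:H} applies to the Hermitian forms $\ell_i(A\xi(v))$.

For each degree $e$ choose a finite set $\Xi_e\subseteq\xi(\OO^3)$ such that the tensors $\xi^{\otimes e}$ with $\xi\in\Xi_e$ form a basis of the span of all the $\xi(v)^{\otimes e}$. Then \eqref{eq:A} is equivalent to $\GG(A)=0$, where
\[
\GG=\big(f_j(A\xi):\ 1\leq j\leq R,\ \xi\in\Xi_{\deg f_j}\big)
\]
is a system of $R'\ll_{R,d}1$ forms in $9s$ variables.

We first check that $\GG$ has large rank. For a form $f$, let $b(f)$ be the codimension of $\{\nabla f=0\}$. For a system, let $b$ denote the minimum of this quantity over the non-trivial complex combinations of forms of equal degree. A linear substitution does not increase $b(f)$, and restriction to a hyperplane lowers it by at most $2$. We also have $B(\FF)\leq b(\FF)$ and $B(\GG)\geq b(\GG)-R'$.

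On matrices $A=x\lambda$, where $\lambda$ is a linear form, a non-trivial combination $\sum c_{j,\xi}f_j(A\xi)$ of degree $e$ becomes
\[
\sum_j\Big(\sum_{\xi\in\Xi_e}c_{j,\xi}\lambda(\xi)^e\Big)f_j(x).
\]
For a suitable $\lambda$ this is a non-trivial combination of the $f_j$. Hence $b(\GG)\geq B(\FF)$.

Let $\Sigma$ be the locus where the full Jacobian matrix of $\GG$ has rank less than $R'$. The critical set of a polynomial has dimension at most that of the critical set of its leading form. Taking the union over all combinations of the forms in $\GG$, we get
\begin{equation}\label{eq:Sigma}
\operatorname{codim}\Sigma\geq B(\FF)-R'.
\end{equation}

\begin{lem}\label{lem:local}
Let $B(\FF)$ be sufficiently large in terms of $R$ and $d$. Let $\F$ be $\R$ or $\Q_p$, and let $x\in\F^s$ be a non-singular zero of $\FF$. Then the matrix $x\tau$ is a limit of non-singular zeros of $\GG$ over $\F$.
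\end{lem}

\begin{proof}
Let $n$ be large in terms of $R$ and $d$. Call an $s\times n$ matrix $U$ bad if $UC\in\Sigma$ for some $n\times9$ matrix $C$ of rank $9$ over the algebraic closure. For fixed $C$ the map $U\mapsto UC$ is onto. So by \eqref{eq:Sigma}, the bad matrices lie in a variety of codimension at least $B(\FF)-R'-9n$, which we may assume exceeds $R$.

The matrices $U$ over $\F$ whose first column is a zero of $\FF$ close to $x$ form an analytic manifold of codimension $R$. No non-empty open subset of it can consist of bad matrices. After moving $x$ by an arbitrarily small amount, we may therefore choose an $n$-dimensional subspace $V\ni x$ with two properties. The differential $d\FF_x$ has rank $R$ on $V$, and no injective $A$ with image in $V$ lies in $\Sigma$. It remains to find injective zeros $A$ of $\GG$ with image in $V$, arbitrarily close to $x\tau$.

Suppose that $\F=\Q_p$. Let $u$ run over a complement of $\F x$ in $V$, and apply Theorem \ref{thm:sub}(1) to the homogeneous components of $\FF(x+u)$. We obtain a subspace $W$ of dimension $8$ such that $\FF$ vanishes on $x+W$, and hence on $\F x\oplus W$. Take $A=x\tau+\varepsilon\iota$, where $\varepsilon\neq0$ is small and $\iota:\F^9\to W$ is injective on $\ker\tau$.

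Suppose that $\F=\R$. Write $V=\R x\oplus V_1\oplus V_2$, where $\dim V_1=R$ and $d\FF_x$ is invertible on $V_1$. Expand $\FF(x+w+u)$ in monomials in $w\in V_1$, and apply Theorem \ref{thm:sub}(2) to the homogeneous components in $u\in V_2$ of the coefficients. We obtain $W\subseteq V_2$ of dimension $8$ and a polynomial map $\Phi$ such that
\[
\FF(x+w+u)=\Phi(w,\|u\|^2)\qquad(w\in V_1,\ u\in W).
\]
By the implicit function theorem, for small $\varepsilon>0$ there is $w_\varepsilon\in V_1$ with $\Phi(w_\varepsilon,\varepsilon^2)=0$, and $w_\varepsilon\to0$ as $\varepsilon\to0$.

The traceless part of the matrix $(v_a\bar v_b)$ has Hilbert--Schmidt norm $\sqrt{2/3}\,\tau(\xi(v))$. So there is a linear map $\iota:\R^9\to W$, injective on $\ker\tau$, with $\|\iota\xi(v)\|=\tau(\xi(v))$ for all $v$. By homogeneity, the injective matrix $A=(x+w_\varepsilon)\tau+\varepsilon\iota$ satisfies \eqref{eq:A}.
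\end{proof}

\subsection*{Proof of Theorem \ref{thm:F}}
We may assume that every $\ell_i$ is positive on the given cone $\Gamma$. Let $\xi_0=\xi(1,0,0)$, so that $(x\tau)\xi_0=x$. By Lemma \ref{lem:local} there is a box $\BB$, centred at a non-singular real zero of $\GG$, such that $A\xi_0\in\Gamma$ for all $A\in\BB$. The lemma also gives, for every $p$, a non-singular zero $A_p$ of $\GG$ over $\Z_p$ for which all the $\ell_i(A_p\xi_0)$ are units.

Let $\mathcal S(P)$ be the set of integer zeros of $\GG$ in $P\BB$, and let $\mathcal D$ be the sum of the degrees in $\GG$. By Theorem \ref{thm:bhb}, $|\mathcal S(P)|\asymp P^{9s-\mathcal D}$. Say that $A$ is \emph{obstructed at $p$} if $p$ divides $\prod_i\ell_i(A\xi(v))$ for all $v\in\OO^3$. This depends only on $A$ modulo $p$. By Theorem \ref{thm:bhb} again, the proportion of $\mathcal S(P)$ obstructed at $p$ tends to a limit $\epsilon_p$, and the existence of $A_p$ shows that $\epsilon_p<1$. For fixed $T$, the proportion obstructed at no prime up to $T$ tends to $\prod_{p\leq T}(1-\epsilon_p)$.

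To handle the large primes, let $\pi(A)\in\Z^e$ be either a row vector $\ell_iA$, with $e=9$, or a pair $(\ell_iA,\ell_jA)$ with $i\neq j$ and $e=18$. The pairs $(A,A')$ with $\pi(A)=\pi(A')$ form a subspace of codimension $e$. On it the system $(\GG(A),\GG(A'))$ has Birch rank at least $B(\FF)-2e-2R'$. By Theorem \ref{thm:bhb}, this system has $O(P^{18s-e-2\mathcal D})$ integer zeros of size $O(P)$ in the subspace. The Cauchy--Schwarz inequality now gives, uniformly for $E\subseteq\Z^e$,
\begin{equation}\label{eq:L2}
\#\{A\in\mathcal S(P):\pi(A)\in E\}\ll\big(|E|P^{-e}\big)^{1/2}\,|\mathcal S(P)|.
\end{equation}

If $A$ is obstructed at a prime $p>2k$, then some $\ell_iA$ is divisible by $p$. This is because $\prod_i\ell_i(A\xi(v))$ has degree $2k$, and the nine entries of $\xi(v)$ are linearly independent polynomials modulo $p$. Thus \eqref{eq:L2} gives $\epsilon_p\ll p^{-9/2}$, so that $\prod_p(1-\epsilon_p)>0$. Only $O(1+P^9T^{-8})$ vectors in $\Z^9$ of size $O(P)$ are divisible by a prime exceeding $T$. So for $T\geq 2k$, the proportion of $\mathcal S(P)$ obstructed at some $p>T$ is $O(T^{-4})+o(1)$. Taking $T$ large, we see that a positive proportion of $\mathcal S(P)$ is obstructed nowhere.

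If one of the forms $\ell_i(A\xi(v))$ is degenerate, or two of them are proportional, then some $\pi(A)$ lies on a fixed proper subvariety. By \eqref{eq:L2} this happens for a proportion $O(P^{-1/2})$ of $\mathcal S(P)$.

Hence there is an integral matrix $A$ satisfying \eqref{eq:A}, with $A\xi_0\in\Gamma$, for which the forms $H_i(v)=\ell_i(A\xi(v))$ satisfy the hypotheses of Theorem \ref{thm:H} with $\LL=\OO^3$ and $b_i=0$. Let $\Omega$ be a small neighbourhood of $(1,0,0)$, so that $A\xi(\Omega)$ lies in a compact subset of $\Gamma$. For every large $X$, Theorem \ref{thm:H} gives a zero $x=A\xi(v)\in\Gamma$ of $\FF$ at which all the $\ell_i(x)$ are primes of size $\asymp X^2$. \qed

\section{Appendix: The elimination lemma.}

We prove Proposition \ref{prop:elim}. Reduce modulo an integer $P\asymp_{m,C}X$, large enough that none of the sums in the statement is changed. It then suffices to prove the inequality on a finite abelian group, with $\E_z$ in place of $\langle\cdot\rangle$ and with implied constant $1$.

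We define sets $\WW_j\subseteq\{0,\ldots,j\}^{2^j}$ recursively. Let $\WW_0$ consist of the one-letter word $0$. For a word $w$ of length $J=2^j$ and $\omega\in\{0,1\}^J$, let $w^\omega$ be the word of length $2J$, with positions indexed by $\{1,\ldots,J\}\times\{0,1\}$, given by
\[
w^\omega_{l,\omega_l}=w_l,\qquad w^\omega_{l,1-\omega_l}=j+1 .
\]
Let $\WW_{j+1}=\{w^\omega:w\in\WW_j,\ \omega\in\{0,1\}^J\}$. The letter $j+1$ does not occur in $w\in\WW_j$, so $w^\omega$ determines both $\omega$ and $w$. Hence $|\WW_{j+1}|=2^{2^j}|\WW_j|$, and $|\WW_j|=2^{2^j-1}$.

Each $w\in\WW_j$ contains the letter $0$ exactly once, say in position $o(w)$. Write $w[i]$ for the word obtained by changing this letter to $i$. Then $w[i]^\omega=w^\omega[i]$.

Let $\epsilon(\theta)=\pm1$ be the sign of $\E_z\prod_iF_i(z+c_i(\theta))$. For $0\leq j\leq m$ put
\[
T_j=\E_z\,\E_{\bth\in\Theta^{2^j}}\prod_{w\in\WW_j}\Big(\epsilon(\theta_{o(w)})\,F_0(z+c_w(\bth))\prod_{i=j+1}^mF_i(z+c_{w[i]}(\bth))\Big).
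\]
Then $T_0$ is the average on the left of the proposition, and $|T_m|$ is at most the average on the right. So it is enough to prove that
\begin{equation}\label{eq:step}
|T_j|^{2^J}\leq T_{j+1}\qquad(0\leq j<m,\ J=2^j).
\end{equation}

In $T_j$ replace $z$ by $z-\sum_lc_{j+1}(\theta_l)$. For any word $u$, this changes the shift $c_u(\bth)$ into
\[
\tilde c_u(\bth)=\sum_{l=1}^J\big(c_{u_l}(\theta_l)-c_{j+1}(\theta_l)\big).
\]
When $u=w[j+1]$, the term with $l=o(w)$ vanishes. Thus every factor involving $F_{j+1}$ is now independent of one of the variables $\theta_l$. Let $\Phi_z(\bth)$ be the product of all the other factors. By \eqref{eq:box} for each $z$, and H\"older's inequality,
\[
|T_j|^{2^J}\leq\E_z\,\E_{(\theta_{l,0},\theta_{l,1})_{l\leq J}}\prod_{\omega\in\{0,1\}^J}\Phi_z(\theta_{1,\omega_1},\ldots,\theta_{J,\omega_J}).
\]
On the right replace $z$ by $z+\sum_l\big(c_{j+1}(\theta_{l,0})+c_{j+1}(\theta_{l,1})\big)$. The shift $\tilde c_u(\theta_{1,\omega_1},\ldots,\theta_{J,\omega_J})$ becomes
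\[
\sum_{l=1}^J\big(c_{u_l}(\theta_{l,\omega_l})+c_{j+1}(\theta_{l,1-\omega_l})\big)=c_{u^\omega}.
\]
The sign attached to $(w,\omega)$ is $\epsilon(\theta_{o(w^\omega)})$. So the right side equals $T_{j+1}$. This proves \eqref{eq:step}, and with it the proposition. \qed

\end{document}
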